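\documentclass[12pt,a4paper]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\ww}{\mathsf{w}}
\newcommand{\sext}{\sigma_{\mathrm{ext}}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
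\newtheorem{defin}[teo]{Definition}
\newtheorem{oss}[teo]{Remark}
\numberwithin{equation}{section}

\title{Three-dimensional derivation of line tension dynamics and of plastic flow from moving dislocations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study dislocation loops driven by the Peach--Koehler force in a three-dimensional anisotropic linear elastic crystal, as the core radius $\eps$ tends to zero. Assuming that straight dislocations are linearly stable, we show that finitely many space curves follow the gradient flow of the line tension energy, with an error $O(1/|\log\eps|)$. We then consider $|\log\eps|$ loops, or somewhat more, gliding on parallel planes that fill a volume, with several Burgers vectors and both signs. Their motion converges to a model of crystal viscoplasticity given by Orowan's law, with a strain gradient back stress in the critical regime. Both results hold as long as the limit is smooth. No regularity of the discrete evolution is assumed.
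\end{abstract}

\noindent{\bf AMS subject classification:} 74C10, 35Q74, 53E10, 35B25.

\section{Introduction}

A metal flows plastically because its dislocations move, and they move under a stress that they themselves help to create. Two reductions of this picture are in constant use (see \cite{HL}). The line tension approximation replaces the action of a dislocation on itself by a force proportional to its curvature. Continuum plasticity replaces many lines by a density, whose motion produces plastic strain through Orowan's law. Our aim is to derive both from three-dimensional elasticity.

In the semi-discrete description a system of loops $\gamma_i$, with Burgers vectors $b_i$ and unit tangents $\tau_i$, is represented by the measure
\begin{equation}\label{mu}
\mu=\sum_i b_i\otimes\tau_i\,\mathcal H^1\res\gamma_i .
\end{equation}
The elastic strain satisfies $\curl\beta=\mu*\varphi_\eps$, where $\varphi_\eps$ is a mollifier at the scale $\eps$ of the core. Conti, Garroni and Ortiz \cite{CGO} proved that on dilute configurations the elastic energy, divided by $|\log\eps|$, $\Gamma$-converges to the relaxation of
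\begin{equation}\label{lt}
\sum_i\int_{\gamma_i}\Psi_0(b_i,\tau_i)\,d\mathcal H^1,
\end{equation}
where $\Psi_0$ is the prelogarithmic energy of a straight line. Garroni, Marziani and Scala \cite{GMS}, whose work is our starting point, obtained the same density from geometrically nonlinear elasticity; see also \cite{CGMa}. With $|\log\eps|$ dislocations the interaction is as large as the self-energy, and one finds energies of strain gradient plasticity. This was shown for straight parallel lines in \cite{GLP,Gi} and for a single slip plane in \cite{CGMu}.

These results are static. In discrete dislocation dynamics \cite{BC,CAWB} the loops move by the gradient flow of the regularised energy. One would like to know whether this motion converges to the gradient flow of \eqref{lt} and, for many loops, to a flow rule of plasticity.

Concerning the first question, the formal expansion of the self-force is classical \cite{GB}. In a single plane, for kernels that admit a comparison principle, convergence to anisotropic curvature flow was proved by Da Lio, Forcadel and Monneau \cite{DFM}. In space, Hudson \cite{Hu} obtained well-posedness at fixed $\eps$ with a regularised dissipation. The closest result is due to Fonseca, Ginster and Wojtowytsch \cite{FGW}, who work with the simplified energy $|\beta|^2$ and a core cut-off. They prove convergence for an $H^1$-type dissipation. For the usual $L^2$ drag they have to assume that the solutions exist and stay regular uniformly in $\eps$.

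Concerning the second question, evolution equations for densities have been derived in a single slip plane \cite{FIM,PS} and for straight parallel lines \cite{MPS,GMPS}. With both signs present, \cite{GMPS} proves convergence if the core radius vanishes slowly with the number of dislocations, and shows that dipoles can otherwise destroy the limit. In three dimensions Bonicatto, Rindler and Turnbull \cite{BRT} pass from lines to fields in a rate-independent model \cite{Ri}, in which the line tension approximation is a modelling hypothesis. We know of no derivation of a three-dimensional flow rule that starts from curved lines with their singular elastic interaction.

We answer both questions up to the first singularity of the limit, for a general elasticity tensor and a general linear drag. Theorem \ref{main1} gives the convergence of finitely many space curves to the line tension flow. Theorem \ref{main2} treats about $h^{-2}$ loops on parallel slip planes at distance of order $h$, with $h^2|\log\eps|\to\lambda\ge0$. In the limit the slip $\zeta_\nu$ carried by the loops with Burgers vector $b_\nu$ solves
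\begin{equation}\label{orowan}
\partial_t\zeta_\nu=\mathsf M_\nu\,|\nabla'\zeta_\nu|\,\Big(b_\nu\cdot(\sigma+\sext)e_3+\lambda\Div'\big(D\Psi_\nu(\nabla'\zeta_\nu)\big)\Big).
\end{equation}
Here $\sigma$ is the stress generated by the plastic strain $\sum_\nu\zeta_\nu b_\nu\otimes e_3$, $\mathsf M_\nu$ is the mobility, $\Psi_\nu(\xi)=\Psi_0(b_\nu,e_3\times\xi)$, and $\nabla'$, $\Div'$ act along the slip planes. For $\lambda>0$ this is a flow rule of strain gradient plasticity. For $\lambda=0$ it is the analogue for curved lines of the Groma--Balogh equations \cite{GrB}. Different families may occupy the same region, and the initial positions may be random. We do not treat changes of topology, nonlinear elasticity, or the continuum limit for intersecting slip systems.

There are two main difficulties. First, the self-force is not a small perturbation of the curvature. At wave number $k$ the rescaled line tension is about $\log(1/\eps k)/|\log\eps|$, so it degenerates at the scale of the core. We show that the remaining coercivity bounds higher derivatives by a power of $|\log\eps|$, and that by interpolation this is enough (Section \ref{sec:reg}). Second, the force between planes is a singular integral of the slip, has no sign, and fails to be bounded in $L^\infty$ by a logarithm. We estimate it in $L^q$ with $q$ of order $|\log h|^{1/2}$, and we use the repulsion within each plane to keep the loops apart (Sections \ref{sec:int} and \ref{sec:proofs}). Calder\'on--Zygmund estimates were used for particle systems by Goodman, Hou and Lowengrub \cite{GHL}, and the use of large exponents goes back to Yudovich \cite{Yu}. Our barrier for the gaps is a discrete version of the modulus of continuity argument of Kiselev, Nazarov and Volberg \cite{KNV}.

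\section{The model and the results}\label{sec:model}

The crystal fills $\R^3$. The elasticity tensor $\CC$ is symmetric and satisfies $\CC F:F\ge c|F+F^T|^2$. For a compactly supported divergence-free measure $\mu$ we denote by $\beta[\mu]$ the decaying solution of $\curl\beta=\mu$, $\Div\CC\beta=0$, both operators acting on rows. We fix an even $\varphi\in C_c^\infty(B_1)$ with integral one, put $\varphi_\eps=\eps^{-3}\varphi(\cdot/\eps)$, and write
\[
\sigma[\mu]=\CC\beta[\mu],\qquad \sigma_\eps[\mu]=\sigma[\mu]*\varphi_\eps*\varphi_\eps,\qquad L=|\log\eps|.
\]
Loops are parametrised by $s\in\T=\R/\mathbb Z$, and a prime denotes $\partial_s$. We write $\sigma[\gamma_j]$ and $\sigma_\eps[\gamma_j]$ for the stresses of the $j$-th term of \eqref{mu}.

Each loop has a \emph{type} $(b,V,\psi,\sD)$, consisting of:
\begin{itemize}
\item a Burgers vector $b\ne0$;
\item a space $V$ of admissible velocities, either $\R^3$ (glide and climb) or a plane through $0$ containing $b$ (pure glide);
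\item a core energy $\psi\colon\R^3\setminus\{0\}\to[0,\infty)$, smooth and positively one-homogeneous;
\item a symmetric drag matrix $\sD(p)$, smooth and positively one-homogeneous in $p\neq0$, positive definite on $p^\perp$, with $\sD(p)p=0$.
\end{itemize}
The energy of the loops is
\[
\mathcal E_\eps=\int_{\R^3}\frac12\CC\beta[\mu*\varphi_\eps]:\beta[\mu*\varphi_\eps]\,dx+\sum_i\int_\T\psi_i(\gamma_i')\,ds .
\]
Let $\sext(t,x)$ be a smooth applied stress and let $\Lambda\geq L$ fix the units of time and stress. The loop $\gamma_i$ stays in a fixed translate of $V_i$ and obeys
\begin{equation}\label{ddd}
P_{V_i}\Big[\sD_i(\gamma_i')\partial_t\gamma_i-\frac1\Lambda\Big(D^2\psi_i(\gamma_i')\gamma_i''+(\sigma_\eps[\mu]^Tb_i)\times\gamma_i'\Big)-(\sext^Tb_i)\times\gamma_i'\Big]=0,
\end{equation}
where $P_V$ is the orthogonal projection and the stresses are evaluated at $\gamma_i$. For $\sext=0$ this is the gradient flow of $\mathcal E_\eps/\Lambda$. It is invariant under reparametrisation.

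Let $\eta_{b,\tau}$ be the strain, homogeneous of degree $-1$, of the straight dislocation $b\otimes\tau\,\mathcal H^1\res\R\tau$. As in \cite{CGO,GMS}, $\Psi_0(b,\tau)>0$ is the integral of $\frac12\CC\eta_{b,\tau}:\eta_{b,\tau}$ over the unit circle of $\tau^\perp$. We extend it one-homogeneously in the second variable, and $D^2\Psi_0$ is the Hessian in that variable. We also need the matrix $\Theta(p,k)$ defined in \eqref{Theta} below. It is the elastic line tension of a straight dislocation with direction $p$ at wave number $k/\eps$.

\begin{defin}\label{stable}
A type is \emph{stable} if there is $c>0$ such that, for all $p,v\in V$ with $|p|=1$ and all $k\ne0$,
\begin{align}
D^2\Psi_0(b,p)v\cdot v&\ge c|v\times p|^2,\label{S1}\\
\big(D^2\psi(p)+\Theta(p,k)\big)v\cdot v&\ge c|v\times p|^2.\label{S2}
\end{align}
\end{defin}

\begin{oss}
Condition \eqref{S1} says that the line tension flow is parabolic. It holds in every isotropic material. Indeed, if $\nu_0\in(-1,\frac12)$ is the Poisson ratio and $|b|=1$, then $\Psi_0$ is a positive multiple of $|p|-\nu_0(b\cdot p)^2/|p|$ (see \cite{HL}). For orthonormal $p,v$ the Hessian of this function is $1+\nu_0(b\cdot p)^2-2\nu_0(b\cdot v)^2>0$.

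Condition \eqref{S2} says that straight dislocations are linearly stable at every wavelength. By Lemma \ref{lem:Theta} it follows from \eqref{S1} if $\psi(p)=\kappa|p|$ and $\kappa$ exceeds a constant independent of $\eps$, and it always fails if $\psi=0$. The core energy is thus needed for stability, although it does not appear in the limit.
\end{oss}

\begin{teo}[Line tension dynamics]\label{main1}
Consider a fixed number of loops of stable types and let $\Lambda=|\log\eps|$. Let $\bar\gamma_i$ be smooth solutions on $[0,T]$, each lying in a fixed translate of $V_i$, of
\begin{equation}\label{ltflow}
P_{V_i}\big[\sD_i(\bar\gamma_i')\partial_t\bar\gamma_i-D^2\Psi_0(b_i,\bar\gamma_i')\bar\gamma_i''-(\sext^Tb_i)\times\bar\gamma_i'\big]=0,
\end{equation}
which are embedded and pairwise disjoint at each time. For small $\eps$ the system \eqref{ddd}, with the same initial curves, has a smooth solution on $[0,T]$. It is unique up to reparametrisation and, suitably parametrised, it satisfies
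\[
\sup_{t\le T}\|\gamma_i(t)-\bar\gamma_i(t)\|_{C^1}\le\frac{C}{|\log\eps|},\qquad \lim_{\eps\to0}\,\sup_{t\le T}\|\gamma_i(t)-\bar\gamma_i(t)\|_{C^2}=0 .
\]
\end{teo}

We turn to many loops. Fix stable types $(b_\nu,V,\psi_\nu,\sD_\nu)$, $\nu=1,\dots,J$, with $V=e_3^\perp$, and nonnegative densities $\varrho_\nu\in C_c^\infty((0,1)^2)$. Points $y=(a,z)\in[0,1]^2$ are called labels. A \emph{family} is a smooth embedding $X_\nu\colon\T\times[0,1]^2\to\R^3$ with $X_\nu(s,a,z)\cdot e_3=z$. We orient the loops $X_\nu(\cdot,y)$ clockwise and let them grow with $a$; the opposite sign is obtained by reversing $b_\nu$. Different families may overlap.

The slip $\zeta_\nu\in C_c^\infty(\R^3)$ at $x$ is the integral of $\varrho_\nu(a,x_3)$ over those $a$ for which $X_\nu(\cdot,a,x_3)$ encloses $x$. By Stokes' theorem the dislocation density of $X=(X_\nu)$ is
\begin{equation}\label{muX}
\mu_X=-\curl\sum_\nu\zeta_\nu\, b_\nu\otimes e_3=\sum_\nu b_\nu\otimes\frac{\varrho_\nu X_\nu'}{|\det\nabla X_\nu|}\circ X_\nu^{-1}.
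\end{equation}
For $\lambda\in[0,1]$ the continuum evolution is
\begin{equation}\label{cdd}
P_V\Big[\sD_\nu(X_\nu')\partial_tX_\nu-\lambda D^2\Psi_0(b_\nu,X_\nu')X_\nu''-\big((\sigma[\mu_X]+\sext)^Tb_\nu\big)\times X_\nu'\Big]=0.
\end{equation}
A smooth solution is required to consist of families at each time. The slips then solve \eqref{orowan} where $\nabla'\zeta_\nu\ne0$, with $\mathsf M_\nu^{-1}=\sD_\nu(e_3\times n)n\cdot n$ and $n=\nabla'\zeta_\nu/|\nabla'\zeta_\nu|$. Elsewhere $\partial_t\zeta_\nu=0$.

\begin{prop}[The limit problem]\label{lwp}
For every $\lambda\in[0,1]$ and all initial families, \eqref{cdd} has a smooth solution for a positive time. If $X=X^\lambda$ is a smooth solution on any interval $[0,T]$, then for $\lambda'\in[0,1]$ near $\lambda$ there is a smooth solution $X^{\lambda'}$ on $[0,T]$ with parameter $\lambda'$ and the same initial data, and $X^{\lambda'}\to X$ in $C^\infty$ as $\lambda'\to\lambda$.
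\end{prop}

The discrete loops are selected from the initial families as follows.

\begin{defin}\label{labels}
Fix $C_0>2$. Finite sets of labels $y_i=(a_i,z_i)\in[C_0^{-1},1-C_0^{-1}]^2$, indexed by the disjoint union $I_1\cup\dots\cup I_J$, are \emph{$h$-distributed} if:
\begin{enumerate}[(a)]
\item $|z_i-z_j|\ge h/C_0$ whenever $z_i\ne z_j$;
\item if $z_i=z_j$ and $i\ne j$, then $i,j$ belong to the same $I_\nu$ and $|a_i-a_j|\ge h/C_0$;
\item for every $\nu$ and every half-open coordinate square $Q\subset\R^2$ of side $r\ge h$,
\[
\Big|\#\{i\in I_\nu:y_i\in Q\}-\frac1{h^2}\int_Q\varrho_\nu\,dy\Big|\le C_0\frac rh|\log h| .
\]
\end{enumerate}
\end{defin}

Condition (c) allows the fluctuations of a random sample. For example, assign the planes $z\in h\mathbb Z$ cyclically to the families, take $M\ge J\max_\nu\|\varrho_\nu\|_\infty$, and occupy the sites $a\in h\mathbb Z/M$ independently with probability $J\varrho_\nu(a,z)/M$. By Hoeffding's inequality and a union bound, the resulting labels are $h$-distributed, for a suitable $C_0$, with probability tending to one.

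\begin{teo}[Plastic flow]\label{main2}
Let $h=h_\eps$ satisfy
\begin{equation}\label{regime}
|\log\eps|\le h^{-2}\le|\log\eps|^{21/20},\qquad \lambda_\eps:=h^2|\log\eps|\to\lambda\in[0,1],
\end{equation}
and let $\Lambda=h^{-2}$. Let $X$ be a smooth solution of \eqref{cdd} on $[0,T]$. There are $C,\eps_0>0$ such that, for $\eps<\eps_0$ and all $h$-distributed labels, the system \eqref{ddd} with initial loops $X_\nu(0,\cdot,y_i)$ of type $\nu$, $i\in I_\nu$, has a smooth solution on $[0,T]$. It is unique up to reparametrisation, its loops stay embedded and disjoint, and the following hold.
\begin{enumerate}[(i)]
\item In a suitable parametrisation, for all $i\in I_\nu$, $s\in\T$ and $t\le T$,
\[
|\gamma_i(t,s)-X_\nu^{\lambda_\eps}(t,s,y_i)|\le h\exp\big(C\sqrt{|\log h|}\big).
\]
\item For every $t\le T$, as $\eps\to0$, $h^2\mu(t)\overset{*}{\rightharpoonup}\mu_X(t)$ and
\[
h^4\mathcal E_\eps(t)\to\int_{\R^3}\frac12\CC\beta[\mu_X]:\beta[\mu_X]\,dx+\lambda\sum_\nu\int_{\R^3}\Psi_\nu(\nabla'\zeta_\nu)\,dx .
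\]
\end{enumerate}
\end{teo}

The error in (i) is essentially the spacing of the loops. The exponent $21/20$ has not been optimised.

\section{Asymptotics for the self-force}\label{sec:self}

\subsection{Straight dislocations}

For $\xi\ne0$ put $\CC_\xi F=\CC(F+v\otimes\xi)$, where $v$ is the unique vector for which $(\CC_\xi F)\xi=0$. The map $\CC_\xi$ is symmetric and nonnegative, and it is smooth, even and zero-homogeneous in $\xi$. If $\mu=\curl\ww$, then $\widehat{\sigma[\mu]}=\CC_\xi\hat\ww$. We write this as $\sigma[\mu]=H*\ww$. Define matrix kernels $G^{b\tilde b}$ and $K^{b\tilde b}$ by
\[
\hat G^{b\tilde b}(\xi)\tilde p\cdot p=|\xi|^{-4}\,\CC_\xi\big(\tilde b\otimes(\xi\times \tilde p)\big):\big(b\otimes(\xi\times p)\big),\qquad K^{b\tilde b}p=\curl(G^{b\tilde b}p).
\]
Away from the origin $G$, $K$, $H$ are smooth and homogeneous of degrees $-1$, $-2$, $-3$. Moreover $G$ is even and $K$ is odd. A subscript $\delta$ denotes convolution with $\varphi_\delta*\varphi_\delta$. If $\mathcal K$ is one of these kernels and $-n$ is its degree, then by scaling
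\begin{equation}\label{ker}
|\nabla^j\mathcal K_\delta(x)|\le\frac{C_j}{(|x|+\delta)^{n+j}},\qquad |\nabla^j(\mathcal K_\delta-\mathcal K)(x)|\le\frac{C_j\,\delta}{|x|^{n+j}(|x|+\delta)} .
\end{equation}
Taking $\hat\ww=i\xi\times\hat\mu/|\xi|^2$, row by row, we obtain Mura's formula
\begin{equation}\label{mura}
\sigma_\eps[\gamma_j](x)^Tb=\int_\T K^{bb_j}_\eps(x-\gamma_j(r))\gamma_j'(r)\,dr,
\end{equation}
and the elastic part of $\mathcal E_\eps$ takes the form
\begin{equation}\label{double}
\frac12\sum_{i,j}\int_\T\int_\T G_\eps^{b_ib_j}(\gamma_i(s)-\gamma_j(r))\gamma_j'(r)\cdot\gamma_i'(s)\,dr\,ds.
\end{equation}
From now on in this section the type is fixed, $G=G^{bb}$, $K=K^{bb}$ and $\Psi_0=\Psi_0(b,\cdot)$. The matrix $G$ is symmetric, and for constant vectors $v,p,w$
\begin{equation}\label{KG}
(Kv\times p)\cdot w=\partial_pG\,v\cdot w-\partial_wG\,v\cdot p .
\end{equation}

\begin{lem}\label{ident}
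For $p\ne0$, $v\in\R^3$ and $d\notin\R p$ we have
\begin{gather}
\Psi_0(p)=G(p)p\cdot p,\label{id1}\\
D^2\Psi_0(p)v=-\big(\nabla K(p)[v]p+2K(p)v\big)\times p,\label{id2}\\
\int_\R\big(K(d-rp)p\times p\big)\cdot d\,dr=2\Psi_0(p).\label{id3}
\end{gather}
\end{lem}

\begin{proof}
Let $|p|=1$ and $\phi=\varphi_1-\varphi_R$ with $R$ large. The energy per unit length of $\eta_{b,p}*\phi$ is $\Psi_0(p)\log R+O(1)$. By Plancherel's theorem on $p^\perp$ it equals
\[
\frac1{8\pi^2}\int_{p^\perp}\hat\phi^2\,\hat Gp\cdot p\,d\xi=\frac12\int_\R(G*\phi*\phi)(rp)p\cdot p\,dr=G(p)p\cdot p\,\log R+O(1).
\]
This proves \eqref{id1}. By \eqref{KG} and Euler's identity, at the point $p$,
\begin{align*}
(Kv\times p)\cdot w&=-Gv\cdot w-\partial_wG\,v\cdot p,\\
(\nabla K[v]p\times p)\cdot w&=-2\partial_vG\,p\cdot w-\partial_v\partial_wG\,p\cdot p.
\end{align*}
Comparing with the second derivative of \eqref{id1} gives \eqref{id2}. Finally, by \eqref{KG} the integral in \eqref{id3} equals $-\int\partial_dG(d-rp)p\cdot p\,dr$. Euler's identity gives $-\partial_dG(d-rp)=\frac{d}{dr}\big(rG(d-rp)\big)$, and $rG(d-rp)\to\pm G(p)$ as $r\to\pm\infty$.
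\end{proof}

Linearising the Peach--Koehler force at the line $s\mapsto sp$ gives the Fourier multiplier $-k^2\Theta(p,\eps k)$, where
\begin{equation}\label{Theta}
\Theta(p,k)v=-\frac1{k^2}\int_\R\Big((1-\cos kr)\nabla K_1(rp)[v]p+k\sin(kr)K_1(rp)v\Big)dr\times p .
\end{equation}
Since $\Theta(\ell p,k)=\ell^{-1}\Theta(p,k/\ell)$ for $\ell>0$, condition \eqref{S2} extends to $p$ in compact subsets of $V\setminus\{0\}$.

\begin{lem}\label{lem:Theta}
For $|p|=1$ we have $\Theta p=\Theta^Tp=0$ and, uniformly in $p$ and $k$,
\[
\Theta(p,k)=D^2\Psi_0(p)\log_+\frac1{|k|}+O\Big(\frac1{1+|k|}\Big).
\]
If $v\perp p$ and $v\neq0$, then $\Theta(p,k)v\cdot v<0$ for large $k$.
\end{lem}

\begin{proof}
Clearly $\Theta v\perp p$, and for $v=p$ the integrand is the derivative of $(1-\cos kr)K_1(rp)p$. For $|k|\ge1$ the expansion follows from \eqref{ker}. For $|k|\le1$ the regions $|r|\le1$ and $|r|\ge1/|k|$ contribute $O(1)$. In between, at a cost $O(1)$, we replace $K_1$, $1-\cos kr$, $\sin kr$ by $K$, $k^2r^2/2$, $kr$, and we use \eqref{id2}. Lastly, by \eqref{KG} and the smoothness of $K_1$,
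\[
\lim_{k\to\infty}k^2\Theta v\cdot v=\int_\R\partial_v^2G_1(rp)p\cdot p\,dr=-\frac1{4\pi^2}\int_{p^\perp}(\xi\cdot v)^2\hat\varphi^2\,\hat Gp\cdot p\,d\xi .
\]
This is negative, because $\hat Gp\cdot p\ge0$ and $\Psi_0(p)>0$.
\end{proof}

\subsection{Curved dislocations}

Let $\gamma$ be a smooth loop with $M^{-1}|r|\le|\gamma(s)-\gamma(s-r)|\le M|r|$ for $|r|\le\frac12$. Constants may depend on $M$, and $\|\cdot\|_q$ is the norm of $L^q(\T)$. We write $\Delta f=f(s)-f(s-r)$, and integrals in $r$ are over $(-\frac12,\frac12)$. The self-force is
\[
F_\eps=I\times\gamma',\qquad I(s)=\int K_\eps(\Delta\gamma)\gamma'(s-r)\,dr .
\]
Its linearisation with frozen direction $p$ is $\mathcal L_pv=\mathcal J_pv\times p$, where
\[
\mathcal J_pv(s)=\int\Big(\nabla K_\eps(rp)[\Delta v]p+K_\eps(rp)v'(s-r)\Big)dr .
\]
A subscript $\gamma'$ means that $p=\gamma'(s)$ is used at the point $s$. Pairing $r$ with $-r$ and using \eqref{ker}, we find for $M^{-1}\le|p|\le M$
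\begin{equation}\label{max}
|\mathcal J_pv|+|\nabla_p\mathcal J_pv|\le C\mathcal Mv,\qquad \mathcal Mv(s):=\int\frac1{(|r|+\eps)^2}\Big(\int_{s-|r|}^{s+|r|}|v''|\Big)dr.
\end{equation}
By Minkowski's inequality $\|\mathcal Mv\|_2\le CL\|v''\|_2$.

\begin{lem}[Expansion of the self-force]\label{expansion}
\leavevmode
\begin{enumerate}[(i)]
\item If $\|\gamma\|_{C^{2,\theta}}\le M$ for some $\theta\in(0,1)$, then $|F_\eps-L\,D^2\Psi_0(\gamma')\gamma''|\le C_\theta$.
\item In general, with $\mm=1+\|\gamma''\|_\infty$ and $\nn=\mm^2+\|\gamma'''\|_2$,
\[
\|F_\eps\|_\infty\le CL\mm,\qquad\|F_\eps'\|_2\le CL\nn,\qquad\|F_\eps''-\mathcal L_{\gamma'}\gamma''\|_2\le CL\mm\nn .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $p=\gamma'(s)$. Since $K_\eps$ is odd, we may subtract $K_\eps(rp)p$ from the integrand of $I$. In case (i) Taylor's formula shows that what remains is
\[
-\tfrac12r^2\nabla K_\eps(rp)[\gamma''(s)]p-rK_\eps(rp)\gamma''(s)+O(|r|^{\theta-1}).
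\]
By \eqref{ker}, discarding $|r|\le\eps$ and replacing $K_\eps$ by $K$ elsewhere changes the integral by $O(1)$. Homogeneity and \eqref{id2} then give (i).

For (ii), note that $\Delta\gamma$ and $rp$ have modulus comparable to $|r|$ and differ by at most $\mm r^2$. Hence
\begin{equation}\label{freeze}
|\nabla^jK_\eps(\Delta\gamma)-\nabla^jK_\eps(rp)|\le C\mm(|r|+\eps)^{-1-j},
\end{equation}
and so $|I|\le CL\mm$. Set
\[
\tilde{\mathcal J}v=\int\Big(\nabla K_\eps(\Delta\gamma)[\Delta v]\gamma'(s-r)+K_\eps(\Delta\gamma)v'(s-r)\Big)dr.
\]
From \eqref{freeze} and $\|\Delta v\|_2\le|r|\|v'\|_2$ we get $\|\tilde{\mathcal J}v-\mathcal J_{\gamma'}v\|_2\le CL\mm\|v'\|_2$. Now $I'=\tilde{\mathcal J}\gamma'$, so $\|I'\|_2\le CL\nn$ by \eqref{max}. Moreover $I''=\tilde{\mathcal J}\gamma''+W$, where
\[
W=\int\Big(\nabla^2K_\eps(\Delta\gamma)[\Delta\gamma',\Delta\gamma']\gamma'(s-r)+2\nabla K_\eps(\Delta\gamma)[\Delta\gamma']\gamma''(s-r)\Big)dr.
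\]
If we replace $\Delta\gamma$, $\Delta\gamma'$, $\gamma'(s-r)$, $\gamma''(s-r)$ by $rp$, $r\gamma''(s)$, $p$, $\gamma''(s)$, the integrand becomes odd in $r$. Estimating the errors by \eqref{ker} and \eqref{freeze} gives $|W|\le C(L\mm^3+\mm\,\mathcal M\gamma')$. Thus $\|I''-\mathcal J_{\gamma'}\gamma''\|_2\le CL\mm\nn$, and the product rule concludes the proof.
\end{proof}

Let $\mathcal P_pv=D^2\psi(p)v''+\mathcal L_pv$.

\begin{lem}[G\aa rding inequality]\label{garding}
Let the type be stable, let $\gamma'$ take values in $V$, and let $\|\gamma\|_{C^{1,1/2}}\le M$. There is an absolute constant $A$ such that, for $v\in H^2(\T;V)$,
\[
\int_\T v''\cdot\mathcal P_{\gamma'}v\,ds\ge c\|v''\times\gamma'\|_2^2-\frac CL\|v''\|_2^2-CL^A\|v\|_{H^1}\|v\|_{H^2}.
\]
\end{lem}

\begin{proof}
For constant $p$ the multiplier of $\mathcal L_p$ at $k\in2\pi\mathbb Z\setminus\{0\}$ is $-k^2\Theta(p,\eps k)+O(|k|)$, the error coming from $|r|>\frac12$. Hence Plancherel's theorem and \eqref{S2} give, for $p\in V$,
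\begin{equation}\label{const}
\int v''\cdot\mathcal P_pv\,ds\ge c\|v''\times p\|_2^2-C\|v\|_{H^1}\|v\|_{H^2}.
\end{equation}
For a smooth scalar function $\chi$, the commutator $\mathcal J_p(\chi v)-\chi\mathcal J_pv$ equals
\[
\int\Big(\nabla K_\eps(rp)[\Delta\chi\,v(s-r)]p+K_\eps(rp)\big((\chi'v)(s-r)-\Delta\chi\,v'(s-r)\big)\Big)dr .
\]
By parity we may subtract $r(\chi'v)(s)$ inside the first bracket and $(\chi'v)(s)$ inside the second. It follows that
\begin{equation}\label{comm}
\|\mathcal P_p(\chi v)-\chi\mathcal P_pv\|_2+\|(\chi v)''-\chi v''\|_2\le CL\|\chi\|_{C^2}\|v\|_{H^1}.
\end{equation}
Choose $O(L^4)$ functions $\chi_j$, supported in intervals of length $L^{-4}$, with $\sum_j\chi_j^2=1$ and $\|\chi_j\|_{C^2}\le CL^8$. Let $p_j$ be a value of $\gamma'$ on $\supp\chi_j$, so that $|\gamma'-p_j|\le CL^{-2}$ there. By \eqref{max},
\[
\int v''\cdot\mathcal P_{\gamma'}v\,ds=\sum_j\int\chi_jv''\cdot\chi_j\mathcal P_{p_j}v\,ds+O(L^{-1}\|v''\|_2^2).
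\]
We move $\chi_j$ inside both operators by \eqref{comm}, apply \eqref{const} to $\chi_jv$, and move $\chi_j$ out again. The total cost is at most $CL^A\|v\|_{H^1}\|v\|_{H^2}$. Finally, $\sum_j\|\chi_jv''\times p_j\|_2^2\ge\|v''\times\gamma'\|_2^2-CL^{-2}\|v''\|_2^2$.
\end{proof}

\section{A uniform regularity estimate}\label{sec:reg}

In this section we study one loop of stable type in a given field $S(t,x)$, which stands for $\sigma^Tb$ with $\sigma$ the rescaled stress of all other sources. We assume $L\le\Lambda\le L^2$ and put $\lambda_\eps=L/\Lambda$.

A \emph{chart} is a smooth map $Y(t,s,u)$ into a fixed translate of $V$, defined for $t\in[0,T]$, $s\in\T$ and $u$ in a closed ball centred at the origin of $\R^{\dim V-1}$, which is uniformly bi-Lipschitz in $(s,u)$. Constants depend on the chart only through $T$, the radius of the ball, the bi-Lipschitz constant and bounds on finitely many derivatives. We write $\gamma(t,s)=Y(t,s,u(t,s))$ and
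\[
\sE=\partial_uY,\qquad\sB=\sE^T\sD(\gamma')\sE,\qquad\sN=\sB^{-1}\sE^T.
\]
These are smooth functions of $(t,s,u,u')$, and $\sB$ is uniformly positive for $|u'|\le1$. Every term in the bracket of \eqref{ddd} is orthogonal to $\gamma'$, and $\gamma'$ together with the columns of $\sE$ spans $V$. The equation of motion is therefore equivalent to
\begin{equation}\label{graph}
\partial_tu=\sN\Phi,\qquad\Phi=\frac1\Lambda\big(D^2\psi(\gamma')\gamma''+F_\eps\big)+S(t,\gamma)\times\gamma'-\sD(\gamma')\partial_tY .
\end{equation}

\begin{oss}\label{local}
Letting $k\to\infty$ in \eqref{S2} shows that $\sE^TD^2\psi\,\sE$ is positive. For fixed $\eps$ the kernel $K_\eps$ is smooth. So \eqref{ddd}, written in charts, is a quasilinear parabolic system with smooth nonlocal terms of first order. By the standard theory \cite[Chapter 8]{Lu} it has a unique smooth local solution. This solution can be continued as long as the functions $u_i$ stay away from the boundaries of the charts and bounded in some $C^{2,\theta}$.
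\end{oss}

\begin{prop}\label{key}
There is $\alpha\in[\frac9{10},1)$ such that the following holds for small $\eps$. Let $u$ be a smooth solution of \eqref{graph} on $[0,T']\subset[0,T]$ with $u(0)=0$, and suppose that on this interval
\begin{equation}\label{hyp}
\|u\|_{C^{1,\alpha}}\le L^{-1/4},\qquad|\nabla^jS(t,\gamma(t,s))|\le L^3\quad(j=0,1,2).
\end{equation}
Then on $[0,T']$
\begin{equation}\label{concl}
\|u\|_{C^{2,1-\alpha}}\le1,\qquad\Big|\frac1\Lambda\big(D^2\psi(\gamma')\gamma''+F_\eps\big)-\lambda_\eps D^2\Psi_0(\gamma')\gamma''\Big|\le\frac C\Lambda .
\end{equation}
\end{prop}

\begin{proof}
\textit{Step 1: A polynomial bound in $H^3$.} Of the first condition in \eqref{hyp} we use here only $\|u\|_{C^{1,9/10}}\le1$, which bounds $u$ in $H^{15/8}$. Put $Z=1+\|u\|_{H^4}$. Interpolation gives
\[
\|u\|_{H^2}\le CZ^{1/17},\qquad\|u\|_{H^3}\le CZ^{9/17},\qquad\|u'''\|_4\le C\|u\|_{H^{13/4}}\le CZ^{11/17}.
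\]
Since $\|u''\|_\infty^2\le C\|u\|_{H^2}\|u\|_{H^3}$, the quantities in Lemma \ref{expansion} satisfy $\mm\le CZ^{5/17}$ and $\nn\le CZ^{10/17}$. That lemma and \eqref{hyp} yield
\[
\|\Phi\|_\infty\le CL^3\mm,\qquad\|\Phi'\|_2\le CL^3\nn,\qquad\|\Phi''-\Lambda^{-1}\mathcal P_{\gamma'}\gamma''\|_2\le CL^3\mm\nn .
\]
We also have $\|\sN'\|_\infty+\|\sB'\|_\infty\le C\mm$ and $\|\sN''\|_2+\|\gamma''''-\sE u''''\|_2\le C\nn$. Therefore
\[
\|\partial_tu\|_{H^1}\le CL^3Z^{10/17},\qquad\|\partial_tu''-\Lambda^{-1}\sN\mathcal P_{\gamma'}\gamma''\|_2\le CL^3Z^{15/17},
\]
and $\|\partial_tu''\|_2\le CL^3Z$ by \eqref{max}. For $e(t)=\frac12\int\sB u'''\cdot u'''\,ds$ we compute
\[
\frac{de}{dt}=-\int\sB u''''\cdot\partial_tu''\,ds-\int\sB'u'''\cdot\partial_tu''\,ds+\frac12\int(\partial_t\sB)u'''\cdot u'''\,ds .
\]
The second term is at most $CL^3Z^{31/17}$. The third is at most
\[
C(1+\|\partial_tu\|_{H^1})\|u'''\|_4^2\le CL^3Z^{32/17}.
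\]
Since $\sB\sN=\sE^T$, the first equals
\[
-\frac1\Lambda\int\gamma''''\cdot\mathcal P_{\gamma'}\gamma''\,ds+O(L^3Z^{32/17}).
\]
We apply Lemma \ref{garding} to $v=\gamma''$. The range of $\sE$ is uniformly transversal to $\gamma'$, so $\|\gamma''''\times\gamma'\|_2\ge cZ-CZ^{10/17}$. For small $\eps$ we obtain
\[
\frac{de}{dt}\le-cL^{-2}Z^2+CL^{A+3}Z^{32/17}.
\]
Thus $e$ decreases whenever $Z$ exceeds a fixed power of $L$. As $e(0)=0$ and $e\le CZ^2$, there is an absolute constant $A'$ such that, for small $\eps$,
\[
\|u\|_{C^{2,1/2}}\le C\|u\|_{H^3}\le L^{A'}\quad\text{on }[0,T'].
\]

\noindent\textit{Step 2: Conclusion.} Let $\theta=1-\alpha$. Interpolating between $C^{1,\alpha}$ and $C^{2,1/2}$, with weight $2\theta/(\frac12+\theta)\le4\theta$ on the latter space, we get
\[
\|u\|_{C^{2,\theta}}\le C_\theta L^{-1/4+4\theta(A'+1/4)}.
\]
We fix $\theta\le\frac1{10}$ so small that the exponent is negative. This gives the first inequality in \eqref{concl}, and the second follows from Lemma \ref{expansion}(i).
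\end{proof}

Now suppose that $Y(t,\cdot,0)$ moves by line tension, with coefficient $\lambda_\eps$, in a smooth field $\bar S$. To be precise, define $\sA=\sN D^2\Psi_0(\gamma')\sE$ and $\sG$, both functions of $(t,s,u,u')$, by
\[
\lambda_\eps\sA u''+\sG=\sN\big(\lambda_\eps D^2\Psi_0(\gamma')\gamma''+\bar S(t,\gamma)\times\gamma'-\sD(\gamma')\partial_tY\big),
\]
and assume $\sG(t,s,0,0)=0$. Constants may now depend on bounds for $\bar S$ and its derivatives. Under the hypotheses of Proposition \ref{key},
\begin{equation}\label{reduced}
\partial_tu=\lambda_\eps\sA u''+\sG+\sN\big((S-\bar S)(t,\gamma)\times\gamma'\big)+O(\Lambda^{-1}).
\end{equation}

\begin{cor}\label{stab}
In this situation let $\delta=\Lambda^{-1}+\sup|(S-\bar S)(t,\gamma)|$, all suprema being over $[0,T']$. Then
\[
\sup\|u\|_{C^{1,\alpha}}\le C\lambda_\eps^{-2}(\delta+\sup\|u\|_\infty).
\]
If $\lambda_\eps=1$, then $\sup\|u\|_{C^{1,\alpha}}\le C\delta$.
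\end{cor}

\begin{proof}
Let $\sA_0=\sA(t,s,0,0)$. Since $|u''|\le1$, equation \eqref{reduced} gives
\[
|\partial_tu-\lambda_\eps\sA_0u''|\le C(|u|+|u'|+\delta).
\]
The function $\tilde u(t,s)=u(\lambda_\eps t,\lambda_\eps s)$, $s\in\R$, satisfies the same inequality with $\lambda_\eps$ replaced by $1$ and with uniformly smooth coefficients. By \eqref{S1}, $\sA_0$ is a product of two uniformly positive symmetric matrices, so the operator is uniformly parabolic. The Gaussian bounds for its fundamental solution and the first two derivatives \cite[Chapter 9]{Fr} show that, over a bounded time $t$, the solution operator maps $L^\infty$ to $C^{1,\alpha}$ with norm at most $Ct^{-(1+\alpha)/2}$. Hence, for bounded $t-t_0$,
\[
\|\tilde u(t)\|_{C^{1,\alpha}}\le\frac{C\|\tilde u(t_0)\|_\infty}{(t-t_0)^{(1+\alpha)/2}}+C\int_{t_0}^t\frac{\|\tilde u(r)\|_{C^1}+\delta}{(t-r)^{(1+\alpha)/2}}\,dr .
\]
We apply the singular Gronwall lemma, with $t_0=\max\{t-1,0\}$ for the first claim and $t_0=0$ for the second, recalling that $u(0)=0$.
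\end{proof}

\section{Estimates of the interaction}\label{sec:int}

In this section time is frozen. We are given families $X_\nu$, a parameter $h$ as in \eqref{regime} and $h$-distributed labels. For $i\in I_\nu$ we consider the loops
\[
\bar\gamma_i(s)=X_\nu(s,y_i),\qquad\gamma_i(s)=X_\nu(s,g_i(s),z_i),\qquad g_i=a_i+u_i,
\]
with $\|u_i\|_{C^1}\le h^{1/2}$. There are at most $C/h$ planes and at most $C/h$ loops in each. Since $\eps$ is smaller than any power of $h$, \eqref{ker} allows us to replace $\sigma_\eps[\gamma_j]$ by $\sigma[\gamma_j]$, with an error $O(h)$, at points whose distance from $\gamma_j$ is at least $ch^{5/4}$.

For $f=(f_i)$ and $q\ge2$ we put $\|f\|_{q,h}^q=h^2\sum_i\int_\T|f_i|^q\,ds$. Since $|u_i'|\le1$,
\begin{equation}\label{sup}
|u_i(s)|\le h+\Big(\frac1h\int_s^{s+h}|u_i|^q\Big)^{1/q}\le h+h^{-3/q}\|u\|_{q,h}.
\end{equation}

\subsection{Loops in different planes}

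\begin{lem}\label{out}
Let $q\ge2$ be such that $\eta:=he^q\le h^{1/2}$, and assume $|u_j|\le\eta$ for all $j$. Then
\[
R_i(s):=h^2\sum_{j:\,z_j\ne z_i}\sigma_\eps[\gamma_j](\gamma_i(s))-\sigma[\mu_X](\gamma_i(s))
\]
satisfies, with $C$ independent of $q$ and $h$,
\[
|R_i|\le C\eta|\log h|^3,\qquad\|R\|_{q,h}\le Cq\|u\|_{q,h}+Ch|\log h|^3 .
\]
\end{lem}

\begin{proof}
Fix $i$ and $x=\gamma_i(s)$.

\noindent\textit{Step 1: The undisplaced loops.} We claim that
\begin{equation}\label{R0}
\Big|h^2\sum_{z_j\ne z_i}\sigma[\bar\gamma_j](x)-\sigma[\mu_X](x)\Big|\le Ch|\log h|^3 .
\end{equation}
First let $f\in C^1(\R^2)$ be supported in a square of side $r=2^nh\le C$, and let $f_m$ be its piecewise average on the dyadic subsquares of side $2^mh$. Write $f=f_n+\sum_{m<n}(f_m-f_{m+1})+(f-f_0)$. The functions $f_m-f_{m+1}$ and $f_n$ are bounded by $C2^mh\|\nabla f\|_\infty$ and $Cr\|\nabla f\|_\infty$, and we apply Definition \ref{labels}(c) on each square where they are constant. The last term is bounded by $Ch\|\nabla f\|_\infty$, and the square contains at most $Cr^2/h^2$ labels. Thus
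\begin{equation}\label{quad}
\Big|h^2\sum_{j\in I_\nu}f(y_j)-\int f\varrho_\nu\,dy\Big|\le Ch|\log h|^2r^2\|\nabla f\|_\infty .
\end{equation}
Now let $f(y)=\sigma_h[X_\nu(\cdot,y)](x)$ be the stress of a loop mollified at scale $h$. If $X_\nu(s_0,y_0)$ is a point of the family nearest to $x$, then $|x-X_\nu(r,y)|\ge c(|r-s_0|+|y-y_0|)$. By \eqref{ker} and \eqref{mura},
\[
|f(y)|\le\frac C{h+|y-y_0|},\qquad|\nabla f(y)|\le\frac C{(h+|y-y_0|)^2}.
\]
We multiply $f$ by a fixed cut-off in $(0,1)^2$, equal to one on the labels and on $\supp\varrho_\nu$, and split it by a dyadic partition of unity centred at $y_0$. This gives $O(|\log h|)$ pieces with $r^2\|\nabla f\|_\infty\le C$, so the left side of \eqref{quad} is at most $Ch|\log h|^3$. Summed over $\nu$, the integrals give $\sigma_h[\mu_X](x)=\sigma[\mu_X](x)+O(h)$. The labels with $z_j=z_i$ contribute $O(h|\log h|)$ to the sum. For the others $\dist(x,\bar\gamma_j)\ge h/C_0$, so
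\[
|f(y_j)-\sigma[\bar\gamma_j](x)|\le Ch(h+|y_j-y_0|)^{-2},
\]
and these errors also contribute $O(h|\log h|)$. This proves \eqref{R0}.

\noindent\textit{Step 2: The slip between the two configurations.} It remains to estimate
\[
\tilde R_i(s)=h^2\sum_{z_j\ne z_i}(\sigma[\gamma_j]-\sigma[\bar\gamma_j])(x).
\]
Let $\chi_j$ be the indicator of the planar region enclosed by $\bar\gamma_j$ minus that of the region enclosed by $\gamma_j$. By Stokes' theorem,
\[
\tilde R_i(s)=\int_{\{\tilde x_3\ne z_i\}}H(x-\tilde x)\,d\ww(\tilde x),\qquad\ww=h^2\sum_j\chi_j\,b_j\otimes e_3\,\mathcal H^2\res\{x_3=z_j\}.
\]
Cover a fixed ball containing all the families by cubes $Q$ of a grid of side $\eta$. With $C_1$ a Lipschitz constant for the $X_\nu$, put
\[
U_Q=h+\sup\{|u_j(r)|:\dist(\bar\gamma_j(r),Q)\le C_1\eta\}\le2\eta,\qquad \sup\emptyset=0.
\]
If $\chi_j\ne0$ at a point $X_\nu(r,a,z_j)\in Q$, then $|a-a_j|\le|u_j(r)|\le U_Q$. At a given point this happens for at most $CU_Q/h$ indices. So on each plane the surface density of $\ww$ in $Q$ is at most $ChU_Q$, and $|\ww|(Q)\le C\eta^3U_Q$. The integral of $|x-\tilde x|^{-3}$ over the plane at height $z$ is $C/|z-z_i|$. Summing over the planes gives $|\tilde R_i|\le C\eta|\log h|$, which proves the first estimate.

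For the second, write
\[
\tilde R_i(s)=H_\eta*\ww(x)-\int_{\{\tilde x_3=z_i\}}H_\eta(x-\tilde x)\,d\ww+\int_{\{\tilde x_3\ne z_i\}}(H-H_\eta)(x-\tilde x)\,d\ww
\]
and let $x\in Q$. By \eqref{ker} the middle term is $O(h)$. In the last term, a cube $Q'$ that touches $Q$ contributes at most
\[
CU_{Q'}\sum_{0<|z-z_i|\le2\eta}\frac h{|z-z_i|}\le CqU_{Q'},
\]
the sum being over the occupied planes. Any other cube contributes at most $C\eta^4U_{Q'}\dist(Q,Q')^{-4}$. Hence $|\tilde R_i(s)|\le R_Q$, where
\begin{equation}\label{RQ}
R_Q=\sup_Q|H_\eta*\ww|+Cq\sum_{Q'}\frac{U_{Q'}}{(1+\dist(Q,Q')/\eta)^4}.
\end{equation}

\noindent\textit{Step 3: Summation.} Put $[U]_q^q=\eta^3\sum_QU_Q^q$, and similarly for other sequences. Each cube meets at most $C\eta^2/h^2$ loops $\gamma_i$, each along a set of parameters of measure at most $C\eta$. So $\|\tilde R\|_{q,h}\le C[R]_q$. By Young's inequality the second term in \eqref{RQ} has norm at most $Cq[U]_q$.

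For the first term we write $H_\eta*\ww=\varphi_\eta*\big(H*(\varphi_\eta*\ww)\big)$. By the Mikhlin--H\"ormander theorem \cite[Theorem 6.2.7]{Gr}, convolution with $H$ has norm at most $Cq$ on $L^q(\R^3)$ for $q\ge2$. With H\"older's inequality on each cube we find
\[
\big[\sup\nolimits_Q|H_\eta*\ww|\big]_q\le C\|H*(\varphi_\eta*\ww)\|_{L^q}\le Cq\|\varphi_\eta*\ww\|_{L^q}\le Cq[U]_q .
\]
Finally, each point $\bar\gamma_j(r)$ is within distance $C\eta$ of a bounded number of cubes. The first inequality in \eqref{sup} therefore gives
\[
[U]_q\le Ch+C(\eta/h)^{3/q}\|u\|_{q,h}=Ch+Ce^3\|u\|_{q,h}.
\]
Since $q\le|\log h|$, the proof is complete.
\end{proof}

\subsection{Loops in the same plane}

Let $\sN_i$ be the matrix of Section \ref{sec:reg} for the chart $X_\nu(s,a_i+u,z_i)$. Define the smooth positive function
\[
\omega_\nu=\frac{2\Psi_0(b_\nu,X_\nu')}{\sD_\nu(X_\nu')\partial_aX_\nu\cdot\partial_aX_\nu},\qquad\text{and put}\quad\omega_i(s)=\omega_\nu(s,g_i(s),z_i).
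\]

\begin{lem}\label{in}
Let $i,j\in I_\nu$ with $z_i=z_j$ and $|u_j''|\le1$. If $\delta:=g_i(s)-g_j(s)$ satisfies $|\delta|\ge h^{5/4}$, then at the point $\gamma_i(s)$ we have $|\nabla^m\sigma_\eps[\gamma_j]|\le C_m|\delta|^{-1-m}$ and
\[
\sN_i\big((\sigma_\eps[\gamma_j]^Tb_\nu)\times\gamma_i'\big)=\frac{\omega_i+O(h^{1/2})}{\delta}+O(|\delta|^{-1/2}).
\]
\end{lem}

\begin{proof}
Since $|u_j'|\le1$, we have $|\gamma_i(s)-\gamma_j(s+r)|\ge c(|r|+|\delta|)$ for $|r|\le\frac12$. This gives the first claim, and also the second when $|\delta|$ is bounded below. For small $|\delta|$ put $p=\gamma_j'(s)$ and $d=\gamma_i(s)-\gamma_j(s)=\delta\,\partial_aX_\nu+O(\delta^2)$. Then $|d-rp|\ge c(|r|+|\delta|)$. Replacing $\gamma_j$ by its tangent line changes the integrand of \eqref{mura} by $O((|r|+|\delta|)^{-1})$. Therefore
\[
\sigma_\eps[\gamma_j]^Tb_\nu=\int_\R K(d-rp)p\,dr+O\big(\big|\log|\delta|\big|\big),
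\]
and the integral is $O(1/|\delta|)$. Both $p$ and $\gamma_i'(s)$ equal $X_\nu'(s,g_i(s),z_i)$ up to $O(h^{1/2}+|\delta|)$, and $\sE=d/\delta+O(\delta)$. The claim now follows from \eqref{id3}.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{main1}]
Choose smooth frames $n_{i,m}(t,s)$ of the normal spaces of $\bar\gamma_i$ in $V_i$. We use the charts $Y_i=\bar\gamma_i+\sum_mu_mn_{i,m}$, on a ball so small that at each time their images are a fixed positive distance apart. Put
\[
\bar S_i=\sext^Tb_i,\qquad S_i=\bar S_i+\frac1L\sum_{j\ne i}\sigma_\eps[\gamma_j]^Tb_i .
\]
Consider the local solution of Remark \ref{local} with $u_i(0)=0$. As long as $\|u_i\|_{C^{1,\alpha}}\le L^{-1/4}$ for all $i$, the field $S_i-\bar S_i$ and its derivatives are $O(1/L)$ on $\gamma_i$. Proposition \ref{key} and Corollary \ref{stab} then give $\|u_i\|_{C^{2,1-\alpha}}\le1$ and $\|u_i\|_{C^{1,\alpha}}\le C/L<L^{-1/4}$. By continuity and Remark \ref{local}, the solution exists on $[0,T]$ and satisfies these bounds. Convergence in $C^2$ follows by interpolation. Any other smooth solution with the same data is locally in time a graph in these charts, and so coincides with this one.
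\end{proof}

\begin{proof}[Proof of Proposition \ref{lwp}]
Let $\tilde X$ be a smooth path of families on $[0,T]$. We look for a solution of the form $X_\nu=\tilde X_\nu+v_\nu\partial_a\tilde X_\nu$, with $v(0)=0$. If $\delta_0$ is small and
\begin{equation}\label{small}
\|v\|_{C^2(\T\times[0,1]^2)}\le\delta_0,
\end{equation}
then the $X_\nu$ are families. As in Section \ref{sec:reg}, \eqref{cdd} becomes a scalar equation for each $v_\nu$, with leading term $\lambda\sA v_\nu''$ and $\sA\ge c$. Let $\mathsf a$ be the primitive of $\sA$ in the variable $v'$ that vanishes at $v'=0$. Dropping the index $\nu$, the equation reads
\begin{equation}\label{veq}
\partial_tv=\lambda\,\partial_s\mathsf a+\mathsf g_0+\lambda\mathsf g_1+\mathsf g_2:\Sigma,\qquad\Sigma=\sigma[\mu_X]\circ X,
\end{equation}
where $\mathsf a$ and the $\mathsf g_j$ are smooth functions of $(t,s,y,v,v')$.

\noindent\textit{Step 1: A priori estimate.} Assume \eqref{small} and let $m\ge4$. By \eqref{muX} and Moser's inequalities for products and compositions, $\|\mu_X\|_{C^1}\le C$ and $\|\mu_X\|_{H^{m-1}}\le C_m(1+\|v\|_{H^m})$. The map $\mu\mapsto\sigma[\mu]$ has order $-1$. Hence $\|\Sigma\|_{C^1}\le C$ and $\|\Sigma\|_{H^m}\le C_m(1+\|v\|_{H^m})$. If $w$ is a derivative of $v$ in $(s,y)$ of order at most $m$, the same inequalities give
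\[
\partial_tw=\lambda(\sA w'+f_1)'+f_0w'+f_2,\qquad\|f_0\|_{C^1}\le C,\quad\|f_1\|_{L^2}+\|f_2\|_{L^2}\le C_m(1+\|v\|_{H^m}).
\]
We multiply by $w$ and integrate by parts in $s$ only. Uniformly in $\lambda\in[0,1]$, we obtain
\begin{equation}\label{tame}
\frac d{dt}\|v\|_{H^m}^2\le C_m(1+\|v\|_{H^m}^2).
\end{equation}

\noindent\textit{Step 2: Existence.} Let $\tilde X$ be constant and equal to the initial datum. For $\lambda>0$ replace $\mu_X(t)$ in \eqref{veq} by $\mu_X(\max\{t-\delta,0\})$. On successive intervals of length $\delta$ we then have scalar quasilinear parabolic equations on $\T$, depending smoothly on the parameter $y$, which are locally solvable. Estimate \eqref{tame} holds with a supremum over earlier times on the right. With $m=4$ it preserves \eqref{small} for a time independent of $\delta$ and $\lambda$, and on this interval it bounds all $H^m$ norms. By compactness we let $\delta\to0$, and then $\lambda\to0$ if required. Smoothness in time follows from the equation.

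\noindent\textit{Step 3: Dependence on $\lambda$.} Let $\tilde X$ be the given solution and let $v$ solve \eqref{veq} with parameter $\lambda'$. Along the path $\tilde X+\theta v\,\partial_a\tilde X$, $\theta\in[0,1]$, the slips are transported with velocity $O(|v|)$, so they change by $O(\|v\|_{L^2})$ in $L^2$. Since convolution with $H$ is bounded on $L^2$, we get $\|\Sigma-\sigma[\mu_{\tilde X}]\circ\tilde X\|_{L^2}\le C\|v\|_{L^2}$. Subtracting the equation satisfied by $v=0$, we find
\[
\partial_tv=\lambda'\partial_s\mathsf a+f_0v'+f_2,\qquad\|f_0\|_{C^1}\le C,\quad\|f_2\|_{L^2}\le C(\|v\|_{L^2}+|\lambda'-\lambda|).
\]
As $\mathsf a\,v'\ge0$, Gronwall's lemma gives $\|v\|_{L^2}\le C|\lambda'-\lambda|$ as long as \eqref{small} holds. By interpolation with \eqref{tame}, $v$ tends to zero in every $H^m$ as $\lambda'\to\lambda$. So for $\lambda'$ near $\lambda$ the inequality \eqref{small} stays strict, and the solution extends to $[0,T]$.
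\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
In Steps 1--4 we write $X$ for $X^{\lambda_\eps}$. By Proposition \ref{lwp} all its bounds are uniform in $\eps$. For $i\in I_\nu$ we use the chart $X_\nu(t,s,a_i+u,z_i)$ and the fields
\[
\bar S_i=(\sigma[\mu_X]+\sext)^Tb_\nu,\qquad S_i=\Big(h^2\sum_{j\ne i}\sigma_\eps[\gamma_j]+\sext\Big)^Tb_\nu .
\]
Note that $\lambda_\eps\ge h^{1/10}$ and $h^{1/2}\le L^{-1/4}$ by \eqref{regime}. Within a plane we number the loops consecutively, by increasing $a$. Consider the conditions
\begin{align}
\|u_i\|_{C^{1,\alpha}}&\le h^{1/2},\label{B1}\\
g_l-g_k&\ge h^{5/4}(l-k)^2\quad\text{in each plane, for }1\le l-k\le h^{-1/8},\label{B2}\\
|u_i|&\le h^{19/20}.\label{B3}
\end{align}
For small $\eps$ they hold strictly at $t=0$, where $u=0$. Suppose that they hold on $[0,T']$. We show that then they hold strictly and that $\|u_i\|_{C^{2,1-\alpha}}\le1$. By Remark \ref{local} and continuity, the solution then exists and satisfies them on $[0,T]$. Uniqueness follows as in Theorem \ref{main1}.

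\noindent\textit{Step 1: The reduced system.} Put $n_1=4C_0h^{-1/20}$. By \eqref{B2}, \eqref{B3} and Definition \ref{labels}(b), for $k<l$ in one plane,
\begin{equation}\label{gaps}
g_l-g_k\ge h^{5/4}(l-k),\qquad\text{and}\qquad g_l-g_k\ge\frac{h(l-k)}{2C_0}\quad\text{if }l-k\ge n_1 .
\end{equation}
Distinct loops are thus at distance at least $ch^{5/4}$. Hence $|\nabla^jS_i|\le Ch^{-15/4}\le L^3$ on $\gamma_i$ for $j\le2$, and Proposition \ref{key} applies. In particular $\|u_i\|_{C^{2,1-\alpha}}\le1$.

Write $j\sim i$ if $j\ne i$ and $z_j=z_i$. By \eqref{gaps},
\begin{equation}\label{sums}
h^2\sum_{j\sim i}\frac1{|g_i-g_j|}\le Ch^{3/4}|\log h|,\qquad h^2\sum_{j\sim i}\frac1{|g_i-g_j|^{1/2}}\le Ch^2\Big(\frac{n_1}{h^{5/8}}+\frac1h\Big)\le Ch .
\end{equation}
So \eqref{reduced} and Lemma \ref{in} give
\begin{equation}\label{system}
\partial_tu_i=\lambda_\eps\sA u_i''+\sG+h^2\sum_{j\sim i}\frac{\omega_i}{g_i-g_j}+f_i,\qquad|f_i|\le C(h+|R_i|).
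\end{equation}
By Lemma \ref{out} with $\eta=h^{19/20}$, we have $|R_i|\le Ch^{19/20}|\log h|^3$.

\noindent\textit{Step 2: Strict inequality in \eqref{B1}.} By \eqref{sums}, Lemma \ref{in} and the bound on $R_i$, we have $|S_i-\bar S_i|\le Ch^{3/4}|\log h|$ on $\gamma_i$. Corollary \ref{stab} and \eqref{B3} yield
\[
\|u_i\|_{C^{1,\alpha}}\le Ch^{-1/5}h^{3/4}|\log h|<h^{1/2}.
\]

\noindent\textit{Step 3: Strict inequality in \eqref{B2}.} Suppose that equality holds at some $(t,s)$ for a pair with $l-k=n$. Then $t>0$, and $n<n_1$ by \eqref{gaps}. At that point
\[
\partial_t(g_l-g_k)\le0,\qquad g_l'=g_k',\qquad g_l''\ge g_k''.
\]
For the two loops, $\sA$ and $\sG$ are the same smooth functions of $(t,s,g,g')$. Since $|g_k''|\le1$, the first two terms of \eqref{system} contribute at least $-C(g_l-g_k)\ge-Ch$ to $\partial_t(g_l-g_k)$.

Applying \eqref{B2} to the pairs $(k,l\mp j)$ and subtracting the equality, we find
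\begin{align*}
0<g_l-g_{l-j}&\le h^{5/4}j(2n-j)&&\text{for }1\le j\le n,\\
g_{l+j}-g_l&\ge h^{5/4}j(2n+j)&&\text{for }1\le j\le h^{-1/8}-n,
\end{align*}
whenever these loops exist. For larger $j$ we have $j\ge n_1$, and we use \eqref{gaps} for $g_{l+j}-g_l$. The loops with index below $k$ give positive terms, which we discard. By partial fractions,
\[
\sum_{j=1}^n\frac1{j(2n-j)}-\sum_{j=1}^\infty\frac1{j(2n+j)}=\frac1{2n}\Big(\frac1n+\sum_{j=1}^{2n-1}\frac1j\Big)-\frac1{2n}\sum_{j=1}^{2n}\frac1j=\frac1{4n^2}.
\]
Therefore
\[
h^2\sum_{j\sim l}\frac1{g_l-g_j}\ge\frac{h^{3/4}}{4n^2}-Ch|\log h|.
\]
By symmetry the same lower bound holds for $-h^2\sum_{j\sim k}(g_k-g_j)^{-1}$. Since $c\le\omega_k,\omega_l\le C$ and $n<n_1$, equation \eqref{system} gives
\[
\partial_t(g_l-g_k)\ge ch^{17/20}-Ch^{19/20}|\log h|^3>0
\]
for small $h$, a contradiction.

\noindent\textit{Step 4: Proof of (i) and strict inequality in \eqref{B3}.} Since $|u_i''|\le1$, $|u_i'|^2\le h$ and $\sG(t,s,0,0)=0$,
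\[
\lambda_\eps\sA u_i''+\sG=\lambda_\eps\sA_0u_i''+\sG_0u_i'+O(|u_i|+\lambda_\eps|u_i'|+h),
\]
where $\sA_0\ge c$ and $\sG_0$ are uniformly smooth functions of $(t,s)$. Let $q\ge2$ and $\phi(u)=|u|^{q-2}u$. We multiply by $\phi(u_i)$ and integrate by parts in the first two terms. The term $-(q-1)\lambda_\eps\int\sA_0|u_i|^{q-2}|u_i'|^2$ absorbs those containing $\lambda_\eps|u_i'|$. What remains is at most $C\int(|u_i|+h)|u_i|^{q-1}$, with $C$ independent of $q$.

In the sum in \eqref{system} we may replace $\omega_i$ by $\omega_{ij}=\frac12(\omega_i+\omega_j)$ at a cost $O(h)$, since $|\omega_i-\omega_j|\le C|g_i-g_j|$. After summation over $i$, each pair $j\sim i$ with $a_i>a_j$ contributes
\[
\omega_{ij}\,\frac{\phi(u_i)-\phi(u_j)}{g_i-g_j}\le C\,\frac{|u_i|^{q-1}+|u_j|^{q-1}}{a_i-a_j}.
\]
Indeed $g_i>g_j$, so the left side is positive only if $u_i>u_j$, and then $g_i-g_j\ge a_i-a_j$. Moreover $h^2\sum_{j\sim i}|a_i-a_j|^{-1}\le Ch|\log h|$. By H\"older's inequality,
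\[
\frac1q\frac d{dt}\|u\|_{q,h}^q\le C\big(\|u\|_{q,h}+\|R\|_{q,h}+h|\log h|\big)\|u\|_{q,h}^{q-1}.
\]
Lemma \ref{out} now gives a constant $C_2\ge1$, independent of $q$ and $h$, such that for almost every $t$
\begin{equation}\label{gron}
\frac d{dt}\|u\|_{q,h}\le C_2q\|u\|_{q,h}+C_2h|\log h|^3\qquad\text{as long as }\max_i\|u_i\|_\infty\le he^q\le h^{1/2}.
\end{equation}

Put $t_0=1/(4C_2)$ and $q_m=4^m\sqrt{|\log h|}$, for integers $0\le m\le T/t_0+1$. For small $h$ we have $he^{q_m}<h^{19/20}$ for all these $m$. We claim that
\begin{equation}\label{ind}
\max_i\|u_i(t)\|_\infty\le he^{q_m}\qquad\text{for }t\le\min\{mt_0,T'\}.
\end{equation}
This is clear for $m=0$. Assume it for $m$, with $mt_0<T'$, and let $q=q_{m+1}$. At time $mt_0$ we have $\|u\|_{q,h}\le Che^{q/4}$, and also $|\log h|^3\le e^{q/4}$. As long as $t\le(m+1)t_0$ and $\max_i\|u_i\|_\infty\le he^q$, inequality \eqref{gron} gives $\|u\|_{q,h}\le Che^{q/2}$. Since $q^2\ge16|\log h|$, we have $h^{-3/q}\le e^{3q/16}$, and \eqref{sup} yields
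\[
\max_i\|u_i\|_\infty\le h+Che^{11q/16}<he^q .
\]
By continuity \eqref{ind} holds for $m+1$. Taking the largest $m$ proves (i) and the strict inequality in \eqref{B3}.

\noindent\textit{Step 5: Proof of (ii).} We return to the notation of the statement. By \eqref{B1} and Proposition \ref{lwp}, $\gamma_i-X_\nu(t,\cdot,y_i)\to0$ in $C^1$, uniformly in $i$. By \eqref{quad}, $h^2\sum_{i\in I_\nu}\delta_{y_i}\overset*\rightharpoonup\varrho_\nu\,dy$. This gives $h^2\mu\overset*\rightharpoonup\mu_X$.

For the energy we use \eqref{double}. The loops are bounded in $C^2$, so by \eqref{ker} and \eqref{id1} the $i$-th diagonal term, together with the core energy, equals $L\int\Psi_0(b_i,\gamma_i')\,ds+O(1)$. Multiplied by $h^4$, the sum of these terms converges to
\[
\lambda\sum_\nu\int\varrho_\nu\int_\T\Psi_0(b_\nu,X_\nu')\,ds\,dy=\lambda\sum_\nu\int_{\R^3}\Psi_\nu(\nabla'\zeta_\nu)\,dx .
\]
A term with $i\ne j$ is bounded by $C(1+|\log\dist(\gamma_i,\gamma_j)|)$. Hence, for small $\delta$, the pairs with $|z_i-z_j|\le\delta$ contribute at most $C(h|\log h|+\delta|\log\delta|)$ to $h^4\mathcal E_\eps$. On the remaining pairs the terms converge uniformly to a continuous function of the labels. Letting $\eps\to0$ and then $\delta\to0$, we find that the off-diagonal sum converges to the elastic energy of $\mu_X$.
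\end{proof}

\end{document}
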